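\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\cdd}{\mathcal D}
\newcommand{\cff}{\mathcal F}
\newcommand{\cgg}{\mathcal G}
\newcommand{\cnn}{\mathcal N}
\newcommand{\1}{\mathbf 1}
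\newcommand{\les}{\lesssim}
\newcommand{\wei}[1]{\langle #1\rangle}
\newcommand{\vol}{\mathsf v}

\title[Fourier restriction to Brownian paths]{Stochastic sewing and Fourier restriction to Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fourier restriction problem is solved, endpoints included, for the range and for the graph of fractional Brownian motion. The proof is a stochastic sewing argument for operator valued functionals which rests on the martingale type of $L^q$. Optimal estimates for Kahane's Salem sets and for almost every $C^1$ hypersurface are also obtained.
\end{abstract}
\maketitle

\section{Introduction}

The Fourier restriction problem asks for which exponents $p,q$ a given finite measure $\mu$ on $\R^n$ satisfies
\begin{equation}\label{res}
 |\widehat{f\mu}|_{L^q(\R^n)}\le C|f|_{L^p(\mu)}\qquad\forall f\in L^p(\mu).
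\end{equation}
It was raised by Stein for curved hypersurfaces, where the case $p=2$ is answered by the Tomas--Stein theorem \cite{Tom}. Mockenhaupt \cite{Moc} and Mitsis \cite{Mit} observed that the argument of Tomas needs no smooth structure. Their result, with the endpoint due to Bak and Seeger \cite{BS}, reads as follows. If $\mu(\ball(x,r))\les r^a$ and $|\hat\mu(\xi)|\les|\xi|^{-b/2}$ with $0<a,b<n$, then \eqref{res} holds for $p=2$ and $q\ge2+4(n-a)/b$. The most favourable case is that of a Salem measure, for which $a$ and $b$ can be taken arbitrarily close to the dimension $s$ of the support. One then obtains $q>4n/s-2$, whereas the dimension of the support only excludes $q<2n/s$. We refer to \cite{Lab} for a survey of this gap.

Neither end of the gap can be moved in general. Hambrook and {\L}aba \cite{HL} and Chen \cite{Che16} showed, by inserting arithmetic progressions, that the first exponent cannot be lowered for all Salem sets. In the opposite direction, Chen and Seeger \cite{CS} constructed measures which attain $2n/s$ when $n/s$ is an integer. Shmerkin and Suomala \cite{SS} obtained $q=4$ for a class of random measures. {\L}aba and Wang \cite{LW} reached every $q>2n/s$ for Cantor sets whose digits are $\Lambda(p)$ sets.

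The classical Salem sets are, however, the ones found by Kahane \cite{Kah}, namely images of compact sets under Brownian and fractional Brownian motion. To our knowledge, their position in the gap has remained open. For the Brownian path in $\R^3$, the general theorem gives $q>4$ and the dimension excludes $q<3$. Boundedness of a convolution power of $\mu$ is another route to \eqref{res} (see \cite{Che14}), but it produces only even integers $q$. The situation is similar for the graph of linear Brownian motion, where the Fourier decay proved by Fraser and Sahlsten \cite{FS} leads to $q>4$. Restriction to Brownian graphs is studied further by Fraser and de Orellana \cite{FO}, with sufficient and necessary conditions which, as far as we know, do not meet. The purpose of this article is to determine the exact range for paths and for graphs.

\smallskip
We now state the results. Let $B:\R^N\to\R^d$ be a fractional Brownian motion with Hurst parameter $H\in(0,1)$. That is, $B$ is a continuous centered Gaussian field with independent coordinates, $B_0=0$ and $\E|B^i_t-B^i_s|^2=|t-s|^{2H}$. We consider two maps $\Gamma:[0,1]^N\to\R^n$:
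\begin{equation}\label{cases}
\begin{aligned}
 &\text{the range:}&&\Gamma_t=B_t,&&n=d,&&D=Hd;\\
 &\text{the graph:}&&\Gamma_t=(t,B_t),&&n=N+d,&&D=N+Hd.
\end{aligned}
\end{equation}
In both cases, $\Gamma$ sends a cube of side $h$ into a box whose volume is typically of order $h^D$.

\begin{mainthm}\label{thm.A}
Let $\mu$ be the image under $\Gamma$ of the Lebesgue measure on $[0,1]^N$. In the case of the range, assume that $Hd\ge N$. Then almost surely, for all $p\in[1,\infty]$ and $q\in[1,\infty)$, the estimate \eqref{res} holds if and only if
\[
 q>\max(2,p')\,\frac DN .
\]
\end{mainthm}

For Brownian motion in $\R^d$, $d\ge2$, and $p=2$, the condition is $q>d$, to be compared with $q>2d-2$ from the general theorem. For the graph of linear Brownian motion it is $q>3$. The assumption $Hd\ge N$ only leaves out the case in which the occupation measure has a density. The next result covers Kahane's sets and allows for an arbitrary drift.

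\begin{mainthm}\label{thm.B}
Let $0<\alpha<Hd$ and $s=\alpha/H$. Let $\nu$ be a probability measure on $[0,1]^N$ with $\nu(\ball(t,r))\les r^\alpha$ and let $\phi:[0,1]^N\to\R^d$ be a bounded Borel map. Then almost surely the image $\mu$ of $\nu$ under $B+\phi$ satisfies \eqref{res} for $p=2$ and all $q>2d/s$. If $\phi=0$ and the support of $\nu$ has Hausdorff dimension $\alpha$, then almost surely \eqref{res} fails for all $q<2d/s$.
\end{mainthm}

The method also applies to smoother fields. Recall from \cite{HSY} that a Borel subset of a separable Banach space is \emph{prevalent} if some Borel probability measure gives full mass to each of its translates. Prevalent sets are dense.

\begin{mainthm}\label{thm.C}
Let $n=N+d$. For a prevalent $\psi\in C^1([0,1]^N;\R^d)$, the surface measure on the graph of $\psi$ satisfies \eqref{res} with $p=2$ if and only if $q>2n/N$.
\end{mainthm}

When $d=1$, the threshold is $2n/(n-1)$. This is the exponent in Stein's conjecture for the sphere, where it is expected for bounded $f$; here it is reached for $f\in L^2$. On a $C^{1,\beta}$ hypersurface, Knapp's example forces $q\ge2(n+\beta)/(n-1)$ when $p=2$. Hence Theorem \ref{thm.C} cannot hold in any of these smoother classes, and it has no bearing on the sphere itself.

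\smallskip
Our starting point is L\^e's stochastic sewing lemma in Banach spaces \cite{Le21}, which extends \cite{Le20}. There, an additive functional of $B$ is regarded as a single random element of a function space $V$. It is approximated by conditional expectations at dyadic scales. Two consecutive approximations differ by a martingale, and this martingale is estimated through the martingale type of $V$. We need only the following case of that notion.

\begin{definition}
A Banach space $V$ has \emph{martingale type} $2$ if there is a constant $C$ such that $\E|\sum_kd_k|_V^2\le C\sum_k\E|d_k|_V^2$ for every finite square integrable sequence $(d_k)$ of $V$-valued martingale differences.
\end{definition}

For $p=2$, the estimate \eqref{res} says that the additive functional
\begin{equation}\label{form}
 g\longmapsto\int_{[0,1]^N}|\hat g(\Gamma_t)|^2\,dt
\end{equation}
is a bounded quadratic form on $L^{q'}$. The lemma of \cite{Le21} cannot be applied to it as it stands. The space of operators from $L^{q'}$ to $L^q$ contains $\ell^\infty$ and therefore has only trivial type. One could instead sew the kernel $\hat\mu$ in $L^{q/2}$ and use Young's inequality, but this requires $q>4D/N$, twice the correct value.

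What saves the scheme is that \eqref{form} is an integral of \emph{positive forms of rank one}. For such integrals, the martingale type of $L^q$ itself is enough (Theorem \ref{thm.form}). Let $\mu_j$ be the conditional expectation of $\mu$ given the fluctuations of $B$ at scales above $2^{-j}$, and let $[\mu_j]_q$ be the norm of the associated form. We show that for $q>2D/N$ there is $\delta>0$ such that
\begin{equation}\label{intro.step}
 [\mu_{j+1}]_q\le(1+C2^{-j\delta})[\mu_j]_q+C2^{-j\delta}
\end{equation}
for all large $j$. These inequalities can be sewn together without loss. No Fourier decay estimate is used.

Several ingredients have well-known ancestors. For independent samples, inequalities like Theorem \ref{thm.form} go back to Bourgain's solution of the $\Lambda(p)$ problem \cite{Bou}. The role of smoothness of the norm was uncovered by Talagrand \cite{Tal}; see also \cite{Rud,GR}. Comparing level sets up to a factor close to one is in the spirit of Haviv and Regev \cite{HR}. Lemma \ref{lem.cover} is the perceptron argument used by Zhang \cite{Zha}. Martingales of measures with spatial independence are the subject of \cite{SS}, and martingale type is used to prove Fourier decay of random measures in \cite{CHQW}. What is added here is a localization which preserves the factor close to one (Proposition \ref{prop.step}) and the resulting iteration \eqref{intro.step}. It lets us treat samples which are correlated at every scale.

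\smallskip
The article is organized as follows. Section \ref{sec.forms} contains the inequality for quadratic forms. The sewing argument is carried out in Section \ref{sec.sewing}. Theorems \ref{thm.A}--\ref{thm.C} are derived in Section \ref{sec.fbm}. Some facts on Gaussian fields and a non-integrability criterion are proved in Appendix \ref{app}.

\smallskip
We end with our conventions. Measures are positive and finite, and $F_\#\nu$ is the image of $\nu$ under $F$. We write $\hat g(y)=\int e^{-i\zeta\cdot y}g(\zeta)d\zeta$, and likewise for measures. The centered Gaussian law on $\R^d$ with covariance $\rho I$ and its density are both denoted by $\gamma_\rho$. The closed ball of center $x$ and radius $r$ is $\ball(x,r)$, and $q'$ is the exponent conjugate to $q$. The relation $a\les b$ stands for $a\le Cb$, where $C$ depends only on parameters which are kept fixed.

\section{Quadratic forms on spaces of martingale type two}\label{sec.forms}

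In this section, $V$ is a real Banach space of martingale type $2$ with dual $V^*$. We rely on two known facts, both recalled in \cite[Section 2]{Le21}.

\begin{proposition}\label{prop.pisier}\leavevmode
\begin{enumerate}[(a)]
\item \emph{(\cite[Corollary 4.22]{Pis})} There are an equivalent norm $|\cdot|$ on $V$ and a constant $C$ such that $\frac12(|x+y|^2+|x-y|^2)\le|x|^2+C^2|y|^2$ for all $x,y\in V$.
\item \emph{(\cite[Proposition 3.5.30]{HNVW})} For $2\le q<\infty$, the space $L^q(\R^n)$ has martingale type $2$.
\end{enumerate}
\end{proposition}

The first lemma says that functionals on $V$ have few essentially different traces on a finite set.

\begin{lemma}\label{lem.cover}
There is $\kappa=\kappa(V)$ with the following property. Let $\cdd_0$ be a set of $\cnn$ vectors of norm at most $M$ and let $\lambda>0$. Then there is a set $\cgg\subset V^*$ with at most $(2\cnn+1)^{\kappa M^2/\lambda^2}$ elements such that for every $g$ in the unit ball of $V^*$,
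\[
 \min_{g'\in\cgg}\ \max_{v\in\cdd_0}|\wei{g-g',v}|\le\lambda .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the square of the norm in Proposition \ref{prop.pisier}(a), scaled so that $\Psi(x)\ge|x|_V^2$. For some $\kappa>0$, we have $\Psi(x+y)+\Psi(x-y)\le2\Psi(x)+\kappa|y|_V^2$. Since $\Psi$ is convex and continuous, we can fix a subgradient $J(x)\in V^*$ at each point $x$. Then $\Psi(x-y)\ge\Psi(x)-\wei{J(x),y}$, and hence
\begin{equation}\label{smooth}
 \Psi(x+y)\le\Psi(x)+\wei{J(x),y}+\kappa|y|_V^2 .
\end{equation}
Put $\theta=\lambda/(2\kappa M^2)$. Given $g$ in the unit ball of $V^*$, define a sequence starting from $x_0=0$ as follows. If some $v\in\cdd_0\cup(-\cdd_0)$ satisfies $\wei{g-J(x_k),v}>\lambda$, set $x_{k+1}=x_k+\theta v$. Otherwise stop.

By \eqref{smooth}, the function $\Phi(x)=\Psi(x)-\wei{g,x}$ decreases at each step by at least
\[
 \theta\lambda-\kappa\theta^2M^2=\frac{\lambda^2}{4\kappa M^2}.
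\]
Moreover $\Phi(0)=0$ and $\Phi(x)\ge|x|_V^2-|x|_V\ge-1/4$. So the sequence stops after at most $k_*=\lfloor\kappa M^2/\lambda^2\rfloor$ steps, at a point $x$ with $|\wei{g-J(x),v}|\le\lambda$ for all $v\in\cdd_0$. It remains to let $\cgg$ consist of the functionals $J(\theta v_1+\dots+\theta v_{k_*})$ with $v_i\in\cdd_0\cup(-\cdd_0)\cup\{0\}$.
\end{proof}

\begin{definition}\label{def.comp}
Let $m>0$. A pair $(\sigma,\bar\sigma)$ of random measures on a metric space is \emph{$m$-compensated} if there are a filtration $(\cff_k)_{k=0}^K$ and $\cff_k$-measurable random measures $\sigma_k$, each of total mass at most $m$, such that $\sigma=\sum_{k=1}^K\sigma_k$ and
\[
 \sum_{k=1}^K\E(\sigma_k(S)|\cff_{k-1})\le\bar\sigma(S)\quad\text{a.s.}
\]
for every Borel set $S$.
\end{definition}

The following inequality takes the place of the martingale type inequality in the sewing argument. Its error term involves the mass of a single piece and is independent of the number of pieces.

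\begin{theorem}\label{thm.form}
Let $M\ge1$, $u\ge1$ and $\eta\in(0,1/4]$. Let $\cdd\subset V$ be a compact set of vectors of norm at most $M$ which has an $\eta^2/2$-net $\cdd_0\subset\cdd$ of cardinality $\cnn$. Let $(\sigma,\bar\sigma)$ be an $m$-compensated pair on $\cdd$ with $\sigma(\cdd)\le1$. Then, outside an event of probability at most $2e^{-u}$, we have for all $g\in V^*$
\[
 \int\wei{g,v}^2\sigma(dv)\le(1+C\eta)\int\wei{g,v}^2\bar\sigma(dv)+\mathcal E\,|g|_{V^*}^2,
\]
where
\[
 \mathcal E=\eta^2+CmM^2\eta^{-3}(u+\log\cnn)\log(M/\eta)
\]
and $C$ depends only on $V$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Fix a Borel set $S\subset\cdd$ and put $\xi_k=\sigma_k(S)/m\in[0,1]$. By convexity, $e^{\eta\xi_k}\le1+(e^\eta-1)\xi_k$. It follows that
\[
 \E\exp\Big(\eta\sum_k\xi_k-(e^\eta-1)\sum_k\E(\xi_k|\cff_{k-1})\Big)\le1 .
\]
Since $e^\eta-1\le\eta(1+\eta)$, Markov's inequality gives
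\begin{equation}\label{chernoff}
 \P\big(\sigma(S)>(1+\eta)\bar\sigma(S)+mx/\eta\big)\le e^{-x},\qquad x>0 .
\end{equation}

\emph{Step 2.} Let $\lambda_i=\eta(1+\eta)^i$ for $i=0,\dots,I$, where $I$ is the largest index with $\lambda_I\le M$. Put $b_i=M^2/(\eta\lambda_i)^2$. Let $\cgg_i$ be the set given by Lemma \ref{lem.cover} for $\cdd_0$ and the accuracy $\eta\lambda_i/2$, so that
\[
 \log\#\cgg_i\le4\kappa b_i\log(2\cnn+1).
\]
Choose a Borel map $v\mapsto v^\circ$ from $\cdd$ to $\cdd_0$ with $|v-v^\circ|_V\le\eta^2/2$. For $g'\in\cgg_i$, define the deterministic set
\[
 S_{i,g'}=\{v\in\cdd:|\wei{g',v^\circ}|>(1-\eta)\lambda_i\}.
\]
We apply \eqref{chernoff} to each $S_{i,g'}$ with $x=x_i:=b_i(u+4\kappa\log(2\cnn+1))$. Observe that $b_i\ge\eta^{-2}(1+\eta)^{2(I-i)}\ge1+I-i$. Hence, outside an event of probability at most $\sum_ie^{-ub_i}\le2e^{-u}$,
\begin{equation}\label{allsets}
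 \sigma(S_{i,g'})\le(1+\eta)\bar\sigma(S_{i,g'})+mx_i/\eta\qquad\text{for all }i\le I,\ g'\in\cgg_i .
\end{equation}

\emph{Step 3.} Assume \eqref{allsets}. By homogeneity, it suffices to consider $|g|_{V^*}\le1$. Put $F(v)=|\wei{g,v}|$, so that $F\le M$ on $\cdd$. For each $i$, there is $g'\in\cgg_i$ such that for all $v\in\cdd$,
\[
 |\wei{g,v}-\wei{g',v^\circ}|\le\frac{\eta^2}2+\frac{\eta\lambda_i}2\le\eta\lambda_i .
\]
For this $g'$ we have $\{F>\lambda_i\}\subset S_{i,g'}\subset\{F>(1-2\eta)\lambda_i\}$. Given $\lambda\in[\eta,M]$, choose $i$ with $\lambda_i\le\lambda<(1+\eta)\lambda_i$. Then \eqref{allsets} yields
\[
 \sigma(F>\lambda)\le(1+\eta)\,\bar\sigma\Big(F>\frac{1-2\eta}{1+\eta}\lambda\Big)+\frac{CmM^2(u+\log\cnn)}{\eta^3\lambda^2}.
\]
We integrate this against $2\lambda\,d\lambda$ over $[\eta,M]$. The levels $\lambda<\eta$ contribute at most $\eta^2$ to $\int F^2d\sigma$. Since $(1+\eta)^3(1-2\eta)^{-2}\le1+C\eta$, the result follows.
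\end{proof}

\section{Stochastic sewing for the restriction norm}\label{sec.sewing}

\subsection{The results}
Throughout this section, $q\in(2,\infty)$. For a measure $\mu$ on $\R^n$, define
\[
 [\mu]_q=\sup\Big\{\int|\hat g|^2d\mu:\ g\in L^1\cap L^{q'},\ |g|_{L^{q'}}\le1\Big\}.
\]
We use the following elementary properties.
\begin{enumerate}[(P1)]
\item The estimate \eqref{res} holds with $p=2$ if and only if $[\mu]_q<\infty$. This is duality, since $\int g\,\widehat{f\mu}=\int\hat gf\,d\mu$.
\item The functional $[\cdot]_q$ is monotone and sublinear. It is invariant under translations of $\mu$, because these correspond to modulations of $g$. In particular, $[\mu*\varpi]_q\le[\mu]_q$ for every probability measure $\varpi$.
\item If $\mu$ has a bounded density, then $[\mu]_q<\infty$. This follows from the H\"older and Hausdorff--Young inequalities.
\item The functional $[\cdot]_q$ is lower semicontinuous under weak convergence, because each $|\hat g|^2$ is bounded and continuous.
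\end{enumerate}

Write $\R^n=\R^{N_0}\times\R^d$, where $N_0=0$ is allowed. For $\ell,\rho\in(0,1]$, let $\Pi_{\ell,\rho}$ be the product of the uniform law on $[-\ell/2,\ell/2]^{N_0}$ and $\gamma_\rho$. The first result compares a measure with its compensator after both are smoothed by $\Pi_{\ell,\rho}$.

\begin{proposition}\label{prop.step}
Let $L\ge1$, $u\ge1$ and $\eta\in(0,1/4]$. Put
\[
 \vol=\ell^{N_0}\rho^{d/2}\quad\text{and}\quad\mathcal L=u+\log\frac L{\eta\ell\rho}.
\]
Let $(\sigma,\bar\sigma)$ be an $m$-compensated pair on $\R^n$ such that $\sigma$ is carried by $\ball(0,L)$ and has mass at most $1$. Then, outside an event of probability at most $2e^{-u}$, we have for all $g\in L^1\cap L^{q'}$
\begin{multline*}
 \int|\hat g|^2d(\sigma*\Pi_{\ell,\rho})\le(1+C\eta)\int|\hat g|^2d(\bar\sigma*\Pi_{\ell,\rho})\\
 +C\big(\eta^2+m\vol^{-2/q}\eta^{-3}\mathcal L^2\big)|g|_{L^{q'}}^2 ,
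\end{multline*}
where $C$ depends only on $n$ and $q$.
\end{proposition}

We apply this proposition to the following class of random fields.

\begin{assumption}\label{ass}
Let $Y:\R^N\to\R^d$ be a stationary centered Gaussian field with independent coordinates. Each coordinate has the same smooth covariance function $R$, with $R(0)=1$ and $R(t)=0$ for $|t|\ge1$. Let $(Y_j)$ be independent copies of $Y$. Let $H>0$ and let $c_j>0$ satisfy $c_j=2^{-Hj+o(j)}$ as $j\to\infty$. The field $X$ is given by
\[
 X_t=\sum_{j\ge0}c_jY_j(2^jt),\qquad t\in[0,1]^N .
\]
\end{assumption}

By Lemma \ref{lem.growth}, this series converges uniformly almost surely.

\begin{theorem}\label{thm.sewing}
Let $X$ satisfy Assumption \ref{ass} and let $\phi:[0,1]^N\to\R^d$ be a bounded Borel map.
\begin{enumerate}[(i)]
\item Let $\nu$ be a probability measure on $[0,1]^N$ with $\nu(\ball(t,r))\les r^\alpha$ for some $\alpha>0$, and let $\mu=(\phi+X)_\#\nu$. If $q>\max(2,2Hd/\alpha)$, then $[\mu]_q<\infty$ almost surely.
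\item Suppose that $H\le1$ and that $\phi$ is H\"older continuous of every order below $H$. Let $\mu$ be the image of the Lebesgue measure on $[0,1]^N$ under $t\mapsto(t,\phi(t)+X_t)$. If $q>2(N+Hd)/N$, then $[\mu]_q<\infty$ almost surely.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem.allq}
Since $|\widehat{f\mu}|_{L^\infty}\les|f|_{L^2(\mu)}$, finiteness of $[\mu]_q$ passes to all larger $q$. The null sets in Theorem \ref{thm.sewing} can therefore be chosen independently of $q$.
\end{remark}

\subsection{Proofs}

\begin{proof}[Proof of Proposition \ref{prop.step}]
Write $\Pi=\Pi_{\ell,\rho}$ and $\zeta=(\tau,\xi)\in\R^{N_0}\times\R^d$. We first express smoothing by $\Pi$ as an average of forms of rank one, and then apply Theorem \ref{thm.form} to these forms.

\emph{Step 1.} Define
\[
 \mathrm s(\tau)=\prod_{i=1}^{N_0}\frac{\sin(\tau_i/2)}{\tau_i/2},\qquad
 w(\zeta)=\mathrm s(\ell\tau)\,(2\rho/\pi)^{d/4}e^{-\rho|\xi|^2}.
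\]
Let $\vartheta$ be the product of the counting measure on $2\pi\ell^{-1}\Z^{N_0}$ and the Lebesgue measure on $\R^d$. Parseval's identity on the unit cube gives
\[
 \sum_{k\in\Z^{N_0}}\mathrm s(\tau-2\pi k)\,\mathrm s(\tau'-2\pi k)=\mathrm s(\tau-\tau').
\]
Together with a Gaussian integral, this shows that
\[
 \int w(\zeta-a)w(\zeta'-a)\,\vartheta(da)=\mathrm s(\ell(\tau-\tau'))e^{-\rho|\xi-\xi'|^2/2}=\hat\Pi(\zeta-\zeta').
\]
By the Cauchy--Schwarz inequality, the integral converges absolutely and is bounded by $1$ in this sense. For $g\in L^1$ and $y\in\R^n$, Fubini's theorem then yields
\begin{equation}\label{window}
 \int|\hat g(y+y')|^2\,\Pi(dy')=\int\Big|\int g(\zeta+a)w(\zeta)e^{-i\zeta\cdot y}d\zeta\Big|^2\vartheta(da).
\end{equation}

Since $q>2$, we can fix $\beta\in(\frac12,1-\frac1q)$. Factorize $w=w_1w_2$ with
\[
 w_2(\zeta)=\rho^{d/4}e^{-\rho|\xi|^2/2}\prod_{i=1}^{N_0}(1+|\ell\tau_i|)^{-\beta},
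\]
so that
\[
 |w_1(\zeta)|\les e^{-\rho|\xi|^2/2}\prod_{i=1}^{N_0}(1+|\ell\tau_i|)^{\beta-1}.
\]
Put $g_a(\zeta)=g(\zeta+a)w_2(\zeta)$ and $v_y(\zeta)=w_1(\zeta)e^{-i\zeta\cdot y}$. The inner integral on the right-hand side of \eqref{window} equals $\int g_av_y$.

Because $2\beta>1$, we have $\sup_\zeta\int w_2(\zeta-a)^2\vartheta(da)\les1$. As $q'\le2$, Minkowski's inequality gives
\begin{equation}\label{mink}
 \int|g_a|_{L^{q'}}^2\,\vartheta(da)\le\Big|\,g\cdot\Big(\int w_2(\cdot-a)^2\vartheta(da)\Big)^{1/2}\Big|_{L^{q'}}^2\les|g|_{L^{q'}}^2 .
\end{equation}

\emph{Step 2.} Let $V$ be the complex space $L^q(\R^n)$, regarded as a real Banach space. It has martingale type $2$ by Proposition \ref{prop.pisier}(b). Fix $\varepsilon\in(0,1-\frac1q-\beta)$. From the bound on $w_1$ and the inequality $|e^{i\theta}-1|\le2|\theta|^\varepsilon$, we get
\[
 |v_y|_{L^q}\les\vol^{-1/q}\quad\text{and}\quad|v_y-v_{y'}|_{L^q}\les\Big(\frac{|y-y'|}{\ell\rho}\Big)^{\varepsilon}\vol^{-1/q}.
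\]
Hence the deterministic compact set $\cdd=\{v_y:|y|\le L\}$ satisfies the hypotheses of Theorem \ref{thm.form} with
\[
 M=C\vol^{-1/q},\qquad u+\log\cnn\les\mathcal L,\qquad\log(M/\eta)\les\mathcal L .
\]
The images of $\sigma$ and $\bar\sigma|_{\ball(0,L)}$ under $y\mapsto v_y$ form an $m$-compensated pair on $\cdd$.

For $G\in L^{q'}$, the real and imaginary parts of $v\mapsto\int Gv$ are elements of $V^*$ of norm at most $|G|_{L^{q'}}$. By Theorem \ref{thm.form}, outside an event of probability at most $2e^{-u}$, every $G\in L^{q'}$ satisfies
\begin{multline*}
 \int\Big|\int Gv_y\Big|^2\sigma(dy)\le(1+C\eta)\int\Big|\int Gv_y\Big|^2\bar\sigma(dy)\\
 +C\big(\eta^2+m\vol^{-2/q}\eta^{-3}\mathcal L^2\big)|G|_{L^{q'}}^2 .
\end{multline*}
We take $G=g_a$, integrate with respect to $\vartheta(da)$, and conclude by \eqref{window} and \eqref{mink}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sewing}]
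We treat both parts together. In case (i), put $N_0=0$ and $D=Hd$. In case (ii), put $N_0=N$, $D=N+Hd$, $\alpha=N$, and let $\nu$ be the Lebesgue measure on $[0,1]^N$. In both cases $\alpha>2D/q$, and we fix $\delta>0$ such that
\begin{equation}\label{delta}
 (N+5)\delta<\alpha-2D/q .
\end{equation}
Define
\[
 Z^j_t=\phi(t)+\sum_{i<j}c_iY_i(2^it)\quad\text{and}\quad\rho_j=\sum_{i\ge j}c_i^2=2^{-2Hj+o(j)}.
\]
In case (i), let $\mu_j=(Z^j_\#\nu)*\gamma_{\rho_j}$. In case (ii), let $\mu_j$ be the measure with density $\1_{[0,1]^N}(t)\gamma_{\rho_j}(x-Z^j_t)$. Thus $\mu_j$ is the conditional expectation of $\mu$ given $Y_0,\dots,Y_{j-1}$.

Each $\mu_j$ has a bounded density. By Lemma \ref{lem.growth}, $Z^j\to\phi+X$ uniformly, so $\mu_j\to\mu$ weakly. In view of (P3) and (P4), it suffices to show that almost surely
\begin{equation}\label{goal}
 [\mu_{j+1}]_q\le(1+\varepsilon_j)[\mu_j]_q+\varepsilon_j\qquad\text{for all large }j,
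\end{equation}
where $(\varepsilon_j)$ is a summable sequence.

\emph{Step 1: discretization.} Fix a large $j$ and let $i\in\{j,j+1\}$. In case (i), put $\ell=1$ and $\Gamma^i_t=Z^i_t$. In case (ii), put $\ell=2^{-\lceil(1+\delta)j\rceil}$ and $\Gamma^i_t=([t],Z^i_{[t]})$, where $[t]$ is the center of the dyadic cube of side $\ell$ containing $t$. Define
\[
 \mu_{i,j}=(\Gamma^i_\#\nu)*\Pi_{\ell,\rho_i}.
\]
We claim that almost surely, for all large $j$ and both values of $i$,
\begin{equation}\label{compare}
 [\mu_{i,j}]_q\le(1+C2^{-jH\delta/2})[\mu_i]_q,\qquad[\mu_i]_q\le(1+C2^{-jH\delta/2})[\mu_{i,j}]_q .
\end{equation}
In case (i), the two measures coincide. In case (ii), $\mu_{i,j}$ has the density $\1_{[0,1]^N}(t)\gamma_{\rho_i}(x-Z^i_{[t]})$. Choose $H'<H$ with $H'(1+\delta)>H(1+\delta/2)$. By Lemma \ref{lem.growth}, the fields $Z^i$ are almost surely bounded in $C^{H'}$, uniformly in $i$. Hence, for all large $j$,
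\[
 \sup_t|Z^i_t-Z^i_{[t]}|\le2^{-jH\delta/2}\sqrt{\rho_i}.
\]
If $|a|\le\varepsilon\sqrt\rho$ and $\varepsilon\le1$, the mean value theorem gives
\[
 \gamma_\rho(x-a)\le\gamma_\rho(x)+C\varepsilon\,\gamma_{2\rho}(x),\qquad x\in\R^d .
\]
It follows that
\[
 \mu_{i,j}\le\mu_i+C2^{-jH\delta/2}\,\mu_i*(\delta_0\otimes\gamma_{\rho_i}),
\]
where $\delta_0$ is the Dirac mass on $\R^{N_0}$. The same bound holds with $\mu_{i,j}$ and $\mu_i$ interchanged. Now \eqref{compare} follows from (P2).

\emph{Step 2: the martingale step.} Partition $[0,1]^N$ into dyadic cubes of side $2^{-j}$. Sort them into $2^N$ classes according to the parities of their integer coordinates. Two cubes of the same class are at distance at least $2^{-j}$. Since $Y_j$ is Gaussian and $R$ vanishes outside the open unit ball, the restrictions of $Y_j(2^j\cdot)$ to the cubes $Q_1,\dots,Q_K$ of one class are independent.

Let $\cff_k$ be generated by $Y_0,\dots,Y_{j-1}$ and the restrictions of $Y_j(2^j\cdot)$ to $Q_1,\dots,Q_k$. Let $\sigma_k$ be the restriction of $\Gamma^{j+1}_\#(\nu|_{Q_k})$ to $\ball(0,2^j)$. It is $\cff_k$-measurable, because in case (ii) the points $t$ and $[t]$ lie in the same cube $Q_k$. Its mass is at most $m=C2^{-j\alpha}$.

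For $t\in Q_k$, the conditional law of $Z^{j+1}_t$ given $\cff_{k-1}$ is Gaussian with mean $Z^j_t$ and covariance $c_j^2I$. Therefore
\[
 \sigma=\sum_k\sigma_k\quad\text{and}\quad\bar\sigma=\Gamma^j_\#(\nu|_{Q_1\cup\dots\cup Q_K})*(\delta_0\otimes\gamma_{c_j^2})
\]
form an $m$-compensated pair.

We apply Proposition \ref{prop.step} to each class, with $\rho=\rho_{j+1}$, $L=2^j$, $u=j$ and $\eta=2^{-j\delta}$. Then $\mathcal L\les j$ and $\vol^{-2/q}\le2^{j(2D/q+N\delta)+o(j)}$. By \eqref{delta},
\[
 m\vol^{-2/q}\eta^{-3}\mathcal L^2\le2^{-j(\alpha-2D/q-(N+3)\delta)+o(j)}\le2^{-j\delta}
\]
for large $j$. The exceptional events at scale $j$ have total probability at most $2^{N+1}e^{-j}$. By the Borel--Cantelli lemma, almost surely only finitely many of them occur.

Since the fields $Z^j$ are uniformly bounded, the restriction to $\ball(0,2^j)$ has no effect for large $j$. The measures $\sigma*\Pi_{\ell,\rho_{j+1}}$ of the different classes then add up to $\mu_{j+1,j}$. Since $c_j^2+\rho_{j+1}=\rho_j$, the measures $\bar\sigma*\Pi_{\ell,\rho_{j+1}}$ add up to $\mu_{j,j}$. We sum the inequality of Proposition \ref{prop.step} over the classes for a fixed $g$, and afterwards take the supremum over $g$. This gives, almost surely for all large $j$,
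\[
 [\mu_{j+1,j}]_q\le(1+C2^{-j\delta})[\mu_{j,j}]_q+C2^{-j\delta}.
\]
Combined with \eqref{compare}, this proves \eqref{goal}.
\end{proof}

\section{Ranges and graphs of fractional Brownian motion}\label{sec.fbm}

The events considered below are Borel subsets of path space, by (P4). We are thus free to choose a convenient realization of $B$. By Lemma \ref{lem.decomp}, we may assume that
\begin{equation}\label{repr}
 B_t=\phi_0(t)+X_t-X_0,\qquad t\in[0,1]^N,
\end{equation}
where $X$ satisfies Assumption \ref{ass} and $\phi_0$ is a Lipschitz field independent of $X$. The term $-X_0$ only translates the measures under study, which does not change $[\cdot]_q$. Conditioning on $\phi_0$, we see that Theorem \ref{thm.sewing} holds with $B$ in place of $X$.

\begin{proof}[Proof of Theorem \ref{thm.A}]
\emph{Sufficiency.} By Theorem \ref{thm.sewing}, Remark \ref{rem.allq} and (P1), almost surely \eqref{res} holds for $p=2$ and every $q>2D/N$. The case $p>2$ follows because $\mu$ is finite. For $1<p<2$, interpolation with the trivial estimate from $L^1$ to $L^\infty$ gives all $q>p'D/N$. For $p=1$, no finite $q$ satisfies the condition.

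\emph{Necessity of $q>p'D/N$.} Put $\omega(h)=h^{-H}\sup_{t\in[0,h]^N}|B_t|$. Let $f$ be the density with respect to $\mu$ of the image under $\Gamma$ of the Lebesgue measure on $[0,h]^N$. Then $0\le f\le1$ and $\int f\,d\mu=h^N$, so that $|f|_{L^p(\mu)}\le h^{N/p}$.

Consider the frequencies $\zeta$ with $|\xi|\le(2\omega(h)h^H)^{-1}$ and, in the case of the graph, $|\tau|\le(2\sqrt Nh)^{-1}$. They form a set of volume $c\,\omega(h)^{-d}h^{-D}$. For such $\zeta$, we have $|\zeta\cdot\Gamma_t|\le1$ on $[0,h]^N$, and hence $|\widehat{f\mu}(\zeta)|\ge h^N\cos1$. Consequently
\[
 \frac{|\widehat{f\mu}|_{L^q}}{|f|_{L^p(\mu)}}\gtrsim h^{N/p'-D/q}\,\omega(h)^{-d/q}.
\]
By Lemma \ref{lem.flat}, almost surely $\liminf_{h\to0}\omega(h)=0$. On this event, the right-hand side is unbounded whenever $q<\infty$ and $q\le p'D/N$.

\emph{Necessity of $q>2D/N$.} We take $f=1$. Since $\hat\mu$ is bounded, it is enough to show that $\hat\mu\notin L^{2D/N}$ almost surely.

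Suppose first that $D>N$. Let $\Lambda_h$ be the dilation $x\mapsto h^Hx$ for the range and $(t,x)\mapsto(ht,h^Hx)$ for the graph. Let $\cnn(h)$ be the number of boxes $\Lambda_h(k+[0,1)^n)$, $k\in\Z^n$, which meet $\Gamma([0,1]^N)$. For a cube $Q$ of side $h$, the diameter of $\Lambda_h^{-1}\Gamma(Q)$ has the same law as the diameter of $\Gamma([0,1]^N)$, by self-similarity and stationarity of increments. This law has moments of all orders. Hence $\E\cnn(h)\les h^{-N}$ for $h=2^{-j}$. By Fatou's lemma, $\liminf_{h\to0}h^N\cnn(h)<\infty$ almost surely, and Lemma \ref{lem.nonint} applies.

The remaining case is that of the range with $Hd=N$. By Lemma \ref{lem.flat}, stationarity of increments and Fubini's theorem, the following holds almost surely for almost every $t\in(0,1)^N$. There are arbitrarily small $h$ for which $B(t+[0,h]^N)\subset\ball(B_t,r)$ with $r/h^H$ arbitrarily small. For these values, $r^{-d}\mu(\ball(B_t,r))\ge(h^H/r)^d$. Thus $\mu$ has infinite upper density at $\mu$-almost every point. It is therefore not absolutely continuous, and $\hat\mu\notin L^2$.
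\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Since $2d/s=2Hd/\alpha>2$, the first assertion follows from Theorem \ref{thm.sewing}(i), applied with \eqref{repr}, and Remark \ref{rem.allq}.

For the second one, recall that $B$ is H\"older continuous of every order below $H$. So the support of $\mu$ has Hausdorff dimension at most $s$. Suppose that \eqref{res} holds for some $q<2d/s$. Then $\hat\mu\in L^q$, and we may assume that $q>2$ because $\hat\mu$ is bounded. Choose $s'\in(s,2d/q)$. By H\"older's inequality,
\[
 \int|\hat\mu(\xi)|^2|\xi|^{s'-d}d\xi<\infty .
\]
Up to a constant, this integral is the $s'$-energy of $\mu$. Its finiteness forces the support to have dimension at least $s'$ (see \cite[Chapters 2 and 3]{Mat}), which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
For $\psi\in C^1([0,1]^N;\R^d)$, let $\mu_\psi$ be the image of the Lebesgue measure under $t\mapsto(t,\psi(t))$. The surface measure on the graph has a density with respect to $\mu_\psi$ which is bounded above and below. So we may work with $\mu_\psi$. By (P4) and Remark \ref{rem.allq}, the set
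\[
 \mathcal P=\{\psi:[\mu_\psi]_q<\infty\text{ for all }q>2n/N\}
\]
is Borel.

Take $X$ as in Assumption \ref{ass} with $H=1$ and $c_j=2^{-j}(1+j)^{-2}$. A suitable covariance $R$ is constructed in the proof of Lemma \ref{lem.decomp}. By \eqref{growth}, the series defining $X$ converges in $C^1$ almost surely. Theorem \ref{thm.sewing}(ii) gives $\P(\phi+X\in\mathcal P)=1$ for every $\phi\in C^1$. Hence $\mathcal P$ is prevalent.

Conversely, the graph of any $\psi\in C^1$ meets $O(h^{-N})$ cubes of the grid of mesh $h$. Lemma \ref{lem.nonint} with $\Lambda_h=hI$ and $D=n$ shows that $\hat\mu_\psi\notin L^{2n/N}$. As $\hat\mu_\psi$ is bounded, \eqref{res} fails for all $q\le2n/N$.
\end{proof}

\begin{remark}
The independence of the pieces in Step 2 of the proof of Theorem \ref{thm.sewing} fails for the additive Brownian sheet with two or more parameters. That case, which is also considered in \cite{FO}, is not covered by our results.
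\end{remark}

\appendix
\section{Auxiliary estimates}\label{app}

\begin{lemma}\label{lem.growth}
Under Assumption \ref{ass}, there is an almost surely finite random variable $\Theta$ such that the fields $X^j_t=c_jY_j(2^jt)$ satisfy
\begin{equation}\label{growth}
 \sup_{t\in[0,1]^N}\big(|X^j_t|+2^{-j}|\nabla X^j_t|\big)\le\Theta\,c_j\sqrt{1+j},\qquad j\ge0 .
\end{equation}
In particular, $\sum_j|X^j|_{C^{H'}}<\infty$ almost surely for every $0<H'<\min(H,1)$.
\end{lemma}

\begin{proof}
Since $R$ is smooth, $Y$ has a version of class $C^1$. By Fernique's theorem, $\sup_{[0,1]^N}(|Y|+|\nabla Y|)$ has Gaussian tails. The cube $[0,2^j]^N$ is a union of $2^{jN}$ unit cubes. Stationarity, a union bound and the Borel--Cantelli lemma give \eqref{growth}. By interpolation, $|X^j|_{C^{H'}}\les\Theta\,2^{jH'}c_j\sqrt{1+j}$, which is summable.
\end{proof}

The next lemma is a standard finite range decomposition.

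\begin{lemma}\label{lem.decomp}
For $H\in(0,1)$, fractional Brownian motion on $[0,1]^N$ has the same law as $\phi_0+X-X_0$. Here $X$ satisfies Assumption \ref{ass} with $c_j=c2^{-Hj}$ for some $c>0$, and $\phi_0$ is an almost surely Lipschitz field independent of $X$.
\end{lemma}

\begin{proof}
Let $k\ne0$ be a smooth real radial function supported in $\ball(0,1/2)$ and put $K=k*k$. Then $K$ is smooth, radial and positive definite, and it vanishes for $|t|\ge1$. Moreover $0\le K(0)-K(t)\les\min(1,|t|^2)$. We normalize $k$ so that the covariance function
\[
 R(t)=\int_{1/2}^1K(t/r)\,r^{2H-1}dr
\]
satisfies $R(0)=1$. By a change of variables, scaling and radial symmetry,
\[
 \sum_{j\in\Z}2^{-2Hj}\big(R(0)-R(2^jt)\big)=\int_0^\infty\big(K(0)-K(t/r)\big)r^{2H-1}dr=c'|t|^{2H}
\]
with $0<c'<\infty$. Let $Y_j$, $j\in\Z$, be independent fields with covariance $R$ in each coordinate, and put $c=(2c')^{-1/2}$. Then
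\[
 \sum_{j\in\Z}c2^{-Hj}\big(Y_j(2^jt)-Y_j(0)\big)
\]
is a fractional Brownian motion. Let $\phi_0$ be the sum over $j<0$. The expectation of its Lipschitz constant on $[0,1]^N$ is at most
\[
 c\sum_{j<0}2^{(1-H)j}\,\E\sup_{[0,1]^N}|\nabla Y|<\infty .\qedhere
\]
\end{proof}

The following fact is a weak form of Chung's law of the iterated logarithm.

\begin{lemma}\label{lem.flat}
Almost surely, $\liminf_{h\to0}h^{-H}\sup_{t\in[0,h]^N}|B_t|=0$.
\end{lemma}

\begin{proof}
The map $T:B\mapsto2^HB_{\cdot/2}$ preserves the law of $B$. For fixed $s,t$ and $\lambda\to0$, the covariance of $B^i_t$ and $\lambda^{-H}B^i_{\lambda s}$ is $O(\lambda^H+\lambda^{1-H})$. Since $B$ is Gaussian, $T$ is therefore mixing. For every $\varepsilon>0$, the event $\{\sup_{[0,1]^N}|B|<\varepsilon\}$ has positive probability, as does every centered ball under a centered Gaussian measure on a separable Banach space. By the ergodic theorem, $T^jB$ almost surely belongs to this event for infinitely many $j$.
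\end{proof}

Our last lemma is an anisotropic version of a known obstruction; compare \cite{AN}.

\begin{lemma}\label{lem.nonint}
Let $D>N$ and let $\Lambda_h$, $h\in(0,1]$, be positive diagonal matrices with $\det\Lambda_h=h^D$. Let $\mu$ be a probability measure on $\R^n$ which is carried by $\cnn(h)$ of the boxes $\Lambda_h(k+[0,1)^n)$, $k\in\Z^n$. If $\liminf_{h\to0}h^N\cnn(h)<\infty$, then $\hat\mu\notin L^{2D/N}$.
\end{lemma}

\begin{proof}
Define
\[
 I(h)=\iint e^{-|\Lambda_h^{-1}(y-y')|^2/2}\mu(dy)\mu(dy')=\frac{h^D}{(2\pi)^{n/2}}\int|\hat\mu(\zeta)|^2e^{-|\Lambda_h\zeta|^2/2}d\zeta .
\]
We keep only the pairs $y,y'$ which lie in a common box and apply the Cauchy--Schwarz inequality. This gives $I(h)\gtrsim1/\cnn(h)$, and so $\limsup_{h\to0}h^{-N}I(h)>0$.

Suppose that $\hat\mu\in L^q$ with $q=2D/N>2$. For any $r>0$, H\"older's inequality on $\{|\zeta|>r\}$ yields
\[
 I(h)\les h^Dr^n+h^N\,\big|\hat\mu\1_{\{|\zeta|>r\}}\big|_{L^q}^2 .
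\]
Letting first $h\to0$ and then $r\to\infty$, we obtain $h^{-N}I(h)\to0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{HNVW}

\bibitem[AN]{AN} M.~L. Agranovsky and E.~K. Narayanan, \emph{$L^p$-integrability, supports of Fourier transforms and uniqueness for convolution equations}, J. Fourier Anal. Appl. \textbf{10} (2004).

\bibitem[BS]{BS} J.-G. Bak and A. Seeger, \emph{Extensions of the Stein--Tomas theorem}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[Bou]{Bou} J. Bourgain, \emph{Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. \textbf{162} (1989).

\bibitem[Ch14]{Che14} Xianghong Chen, \emph{A Fourier restriction theorem based on convolution powers}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[Ch16]{Che16} Xianghong Chen, \emph{Sets of Salem type and sharpness of the $L^2$-Fourier restriction theorem}, Trans. Amer. Math. Soc. \textbf{368} (2016).

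\bibitem[CHQW]{CHQW} Xinxin Chen, Y. Han, Y. Qiu and Z. Wang, \emph{Harmonic analysis of Mandelbrot cascades -- in the context of vector-valued martingales}, preprint (2024).

\bibitem[CS]{CS} Xianghong Chen and A. Seeger, \emph{Convolution powers of Salem measures with applications}, Canad. J. Math. \textbf{69} (2017).

\bibitem[FO]{FO} J.~M. Fraser and A.~E. de Orellana, \emph{Fourier restriction for the additive Brownian sheet}, preprint.

\bibitem[FS]{FS} J.~M. Fraser and T. Sahlsten, \emph{On the Fourier analytic structure of the Brownian graph}, Anal. PDE \textbf{11} (2018).

\bibitem[GR]{GR} O. Gu\'edon and M. Rudelson, \emph{$L_p$-moments of random vectors via majorizing measures}, Adv. Math. \textbf{208} (2007).

\bibitem[HL]{HL} K. Hambrook and I. {\L}aba, \emph{On the sharpness of Mockenhaupt's restriction theorem}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[HR]{HR} I. Haviv and O. Regev, \emph{The restricted isometry property of subsampled Fourier matrices}, Proceedings of the ACM--SIAM Symposium on Discrete Algorithms (2016).

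\bibitem[HSY]{HSY} B.~R. Hunt, T. Sauer and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem[HNVW]{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach spaces, Vol.~I}, Springer, 2016.

\bibitem[Kah]{Kah} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem[{\L}ab]{Lab} I. {\L}aba, \emph{Harmonic analysis and the geometry of fractals}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem[{\L}W]{LW} I. {\L}aba and H. Wang, \emph{Decoupling and near-optimal restriction estimates for Cantor sets}, Int. Math. Res. Not. (2018).

\bibitem[L\^e20]{Le20} K. L\^e, \emph{A stochastic sewing lemma and applications}, Electron. J. Probab. \textbf{25} (2020), Paper No.~38.

\bibitem[L\^e21]{Le21} K. L\^e, \emph{Stochastic sewing in Banach space}, arXiv:2105.09364.

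\bibitem[Mat]{Mat} P. Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge University Press, 2015.

\bibitem[Mit]{Mit} T. Mitsis, \emph{A Stein--Tomas restriction theorem for general measures}, Publ. Math. Debrecen \textbf{60} (2002).

\bibitem[Moc]{Moc} G. Mockenhaupt, \emph{Salem sets and restriction properties of Fourier transforms}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Pis]{Pis} G. Pisier, \emph{Martingales in Banach spaces}, Cambridge University Press, 2016.

\bibitem[Rud]{Rud} M. Rudelson, \emph{Random vectors in the isotropic position}, J. Funct. Anal. \textbf{164} (1999).

\bibitem[SS]{SS} P. Shmerkin and V. Suomala, \emph{Spatially independent martingales, intersections, and applications}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem[Tal]{Tal} M. Talagrand, \emph{Sections of smooth convex bodies via majorizing measures}, Acta Math. \textbf{175} (1995).

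\bibitem[Tom]{Tom} P.~A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

\bibitem[Zha]{Zha} T. Zhang, \emph{Covering number bounds of certain regularized linear function classes}, J. Mach. Learn. Res. \textbf{2} (2002).

\end{thebibliography}

\end{document}
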